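\documentclass[reqno,11pt]{article}
\usepackage[margin=1.2in,a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\de}{\,\mathrm d}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\BD}{\mathbf D}
\newcommand{\be}{\mathbf e}
\newcommand{\ba}{\mathbf a}
\newcommand{\sS}{\mathsf S}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\ind}{ind}
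\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Sharp growth of Steklov and Laplace eigenvalues on surfaces\\ via the index of harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The optimal upper bound for the $k$-th normalised Steklov eigenvalue of a planar domain, and for the $k$-th normalised Laplace eigenvalue of a sphere, is known to be $8\pi k$. We prove that in genus $\gamma$ both eigenvalues are at most $8\pi k+C\gamma$, with $C$ universal. The coefficient $8\pi$ and the order of the second term are optimal. We also show that the conformal spectrum of every closed surface is eventually an arithmetic progression of difference $8\pi$, and that only finitely many eigenvalues have a maximiser in a given conformal class. Both results come from a lower bound for the spectral index of harmonic maps into spheres, which is proved by counting holomorphic sections of a bundle of infinite rank.
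\end{abstract}

\section{Introduction, main results and setting}

\subsection{Optimisation of higher eigenvalues}

Let $(M,g)$ be a closed connected Riemannian surface and $\Omega\subset M$ a smooth domain with non-empty boundary. The Laplace and Steklov problems
\[
-\Delta_g u=\lambda u \ \text{ in } M,
\qquad\qquad
\begin{cases}\Delta_g u=0&\text{in }\Omega,\\ \del_\nu u=\sigma u&\text{on }\del\Omega\end{cases}
\]
have eigenvalues $0=\lambda_0<\lambda_1\le\dots$ and $0=\sigma_0<\sigma_1\le\dots$, whose scale invariant versions are $\bar\lambda_k=\lambda_k\Area(M)$ and $\bar\sigma_k=\sigma_k\operatorname{Length}(\del\Omega)$. Write $\Sigma_k(\gamma,b)$ for the supremum of $\bar\sigma_k$ over orientable surfaces of genus $\gamma$ with $b$ boundary components. Write $\Lambda_k(\gamma)$ for the supremum of $\bar\lambda_k$ over closed orientable surfaces of genus $\gamma$, and $\Lambda_k(M,[g])$ for its supremum over the conformal class of $g$.

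Karpukhin and Lagac\'e \cite{KL} proved that $\Sigma_k(0,b)$ is saturated by planar domains, and observed that $\Sigma_k(\gamma,b)$ is saturated by domains in surfaces of constant curvature. When the number of boundary components is left free, the Steklov and Laplace problems have the same optimal constants: by \cite{GL,GKL},
\begin{equation}\label{eq:SL}
\sup_{\Omega\subset M}\bar\sigma_k(\Omega,g)=\Lambda_k(M,[g]),\qquad \sup_b\Sigma_k(\gamma,b)=\Lambda_k(\gamma).
\end{equation}
In genus zero the common value is $8\pi k$, by a theorem of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP1}. For the projective plane, Karpukhin \cite{Kar} obtained $8\pi k+4\pi$. The purpose of this paper is to find how the optimal constant grows with $k$ on all other surfaces.

The question goes back to Yau. After the estimate $\Lambda_1(\gamma)\le8\pi(\gamma+1)$ of Yang and Yau \cite{YY}, Korevaar \cite{Kor} showed that $\Lambda_k(\gamma)\le C(\gamma+1)k$. This was made explicit in \cite{KNPP2}, where the bound is $8\pi k\lfloor(\gamma+3)/2\rfloor$. Hassannezhad \cite{Has} separated the two parameters by proving $\Lambda_k(\gamma)\le Ak+B\gamma$, with constants $A,B$ that come from a covering argument. We show that one can take $A=8\pi$. Thus the effect of the topology stays bounded as $k\to\infty$.

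\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that every closed connected surface $(M,g)$, orientable or not, satisfies
\[
\bar\lambda_k(M,g)\le 8\pi k+C\,(2-\chi(M))\qquad\text{for all }k\ge1.
\]
The same bound holds for $\bar\sigma_k(\Omega,g)$, for every smooth domain $\Omega\subset M$.
\end{theorem}

Together with known constructions, this determines the second term up to a constant factor, uniformly in both parameters.

\begin{cor}\label{cor:twosided}
There are universal constants $0<c<C$ such that for all $k\ge1$ and $\gamma\ge0$,
\[
8\pi k+c\gamma\le\sup_b\Sigma_k(\gamma,b)=\Lambda_k(\gamma)\le8\pi k+C\gamma .
\]
\end{cor}

In a fixed conformal class we obtain an exact formula. Let $g_0\in[g]$ be a metric of curvature $\pm1$, or a flat metric of unit area, and set
\[
\varrho=\min(\inj_{g_0},1),\qquad \CA(M,[g])=\int_M\varrho^{-2}\de v_{g_0}.
\]
This quantity is comparable to the number of balls of radius $\varrho$ needed to cover $M$.

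\begin{theorem}\label{thm:conformal}
There is a universal constant $C$ with the following property. For every closed connected surface $(M,g)$ there is a number $\delta(M,[g])\ge0$ such that
\[
\sup_{\Omega\subset M}\bar\sigma_k(\Omega,g)=\Lambda_k(M,[g])=8\pi k+\delta(M,[g])
\qquad\text{for all }k\ge C\CA(M,[g]).
\]
For these $k$, no smooth metric in $[g]$ attains $\Lambda_k(M,[g])$.
\end{theorem}

Colbois and El Soufi \cite{CES} proved that consecutive terms of the sequence $\Lambda_k(M,[g])$ differ by at least $8\pi$, the amount gained by attaching a round sphere. Theorem \ref{thm:conformal} says that their inequality is an equality with finitely many exceptions.

\begin{remark}
We do not compute $C$. Theorem \ref{thm:main} implies that the non-decreasing sequence $\Lambda_k(\gamma)-8\pi k$ converges. Since $\CA$ is unbounded on moduli space, Theorem \ref{thm:conformal} does not decide whether it is eventually constant.
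\end{remark}

\subsection{The spectral index of harmonic maps}

A smooth map $\Phi:M\to\Sph^{n-1}\subset\R^n$ is harmonic if $-\Delta\Phi=\abs{\nabla\Phi}^2\Phi$. Its energy is $E(\Phi)=\int\abs{\nabla\Phi}^2$, and its \emph{spectral index} $\ind(\Phi)$ is the number of negative eigenvalues of the scalar operator $-\Delta-\abs{\nabla\Phi}^2$. A conformal maximiser of $\bar\lambda_k$ yields a harmonic map with $\ind(\Phi)\le k\le E(\Phi)/8\pi$. The next theorem shows that such a map cannot have large energy.

\begin{theorem}\label{thm:index}
There is a universal constant $C$ such that for every closed connected surface $(M,g)$, every $n$ and every harmonic map $\Phi:M\to\Sph^{n-1}$,
\[
\ind(\Phi)\ge\frac{E(\Phi)}{7\pi}-C\CA(M,[g]).
\]
\end{theorem}

The only feature of the number $7$ that we use is that it is less than $8$. For $M=\Sph^2$, lower bounds for the index in terms of the energy are due to Ejiri \cite{Eji} and Karpukhin \cite{Kar}, and they are the basis of the results for the sphere and the projective plane quoted above. They rely on the fact that harmonic spheres come from algebraic curves. This fails in positive genus.

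What is available on any surface is the loop of flat connections associated with a harmonic map, and its Grassmannian model, due to Uhlenbeck \cite{Uhl} and Segal \cite{Seg}. From it we take a bundle of Hilbert spaces whose curvature is non-negative and has rank one. Following an idea of Micallef and Moore \cite{MM}, we turn holomorphic sections into test functions. Over a disc, a boundary condition of Atiyah--Patodi--Singer type \cite{APS} provides about $E/4\pi$ of them, twice the critical number. Many may be only barely negative, however, so that they do not survive being cut off. We make up for this by multiplying them by the complex coordinate and separating real and imaginary parts.

\subsection{Plan of the paper}

Section \ref{sec:conf} derives Theorems \ref{thm:main} and \ref{thm:conformal} and Corollary \ref{cor:twosided} from Theorem \ref{thm:index}. Section \ref{sec:index} contains the proof of Theorem \ref{thm:index}. There we construct the bundle, count negative directions on a disc with Neumann and then with Dirichlet conditions, and finally pack the surface with discs.

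\subsection{Notation}

Both $f_1\ll f_2$ and $f_1=O(f_2)$ stand for $\abs{f_1}\le Cf_2$. Constants are universal unless stated otherwise, and they never depend on $n$. We write $D(x,r)\subset\C$ for a disc, $D_r=D(0,r)$, and $\theta=\arg z$. Hermitian products $\langle\cdot,\cdot\rangle$ are linear in the first variable, and a dot denotes the complex bilinear product. The energy of $\Phi$ in a set $U$ is $E(U)$.

\section{Conformal classes and surgery}\label{sec:conf}

\subsection{Potentials and variational eigenvalues}

For an open subset $U$ of a surface and a bounded function $V\ge0$, put
\[
Q_U(u)=\int_U\abs{\nabla u}^2-V\abs u^2 .
\]
This form depends only on the conformal class and the measure $V\de v$. Its Morse indices on $H^1_0(U)$ and $H^1(U)$ are the \emph{Dirichlet index} and the \emph{Neumann index} of $V$ on $U$. We use the following known facts, with the convention $\Lambda_0=0$.

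\begin{prop}\label{prop:known}
Let $(M,g)$ be a closed connected surface.
\begin{enumerate}
\item[(a)] For $k\ge1$ one has $\Lambda_k(M,[g])\ge\Lambda_{k-1}(M,[g])+8\pi$.
\item[(b)] If this inequality is strict, or if $\Lambda_k(M,[g])$ is attained by a smooth metric, then there is a harmonic map $\Phi$ from $M$ to a sphere with $\ind(\Phi)\le k$ and $E(\Phi)=\Lambda_k(M,[g])$.
\item[(c)] If a bounded $V\ge0$ has index at most $k$ on $M$, then $\int_MV\le\Lambda_k(M,[g])$.
\item[(d)] For $M=\Sph^2$ one has $\Lambda_k=8\pi k$.
\end{enumerate}
\end{prop}

Part (a) is from \cite{CES}. The first case of (b) is the existence theorem of \cite{Pet18,KNPP2}, stated in this form in \cite{Vin}, and the second is in \cite{ESI}. Part (c) says that the supremum does not change if bounded densities are allowed; it follows from the continuity of variational eigenvalues \cite{GKL}. Part (d) is the main result of \cite{KNPP1}.

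We need a localised form of (c).

\begin{lemma}\label{lem:cut}
Let $U$ be an open subset of a closed connected surface $(M,g)$, and let $V\ge0$ be bounded, with Dirichlet index $j$ on $U$. Then for every $\psi\in H^1_0(U)$ with $0\le\psi\le1$,
\[
\int_UV\psi^2-\abs{\nabla\psi}^2\le\Lambda_j(M,[g]).
\]
\end{lemma}

\begin{proof}
For an integer $p\ge1$, consider on $H^1_0(U)$ the functional
\[
I(\phi)=-Q_U(\phi)-\frac1{p+1}\int_UV\phi^{2p+2}.
\]
Replacing $\phi$ by $\min(\abs\phi,1)$ does not decrease $I$. Hence $I$ has a maximiser $\phi$ with values in $[0,1]$, and $-\Delta\phi=V(\phi-\phi^{2p+1})$. Let $V_p=V\phi^{2p+2}$, extended by zero to $M$. Testing the equation with $\phi f^2$, where $f\in C^\infty(M)$, gives
\[
Q_U(\phi f)=\int_U\phi^2\abs{\nabla f}^2-V_pf^2\le\int_M\abs{\nabla f}^2-V_pf^2 .
\]
So $V_p$ has index at most $j$ on $M$. By Proposition \ref{prop:known}(c) and the case $f=1$,
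\[
\Lambda_j(M,[g])\ge\int_MV_p=-Q_U(\phi)\ge I(\phi)\ge I(\psi)\ge-Q_U(\psi)-\frac1{p+1}\int_UV .
\]
Now let $p\to\infty$.
\end{proof}

\subsection{Conformal and global optimisation}

In this subsection Theorem \ref{thm:index} is taken for granted.

\begin{proof}[Proof of Theorem \ref{thm:conformal}]
Suppose that one of the hypotheses of Proposition \ref{prop:known}(b) holds for $k$, and let $\Phi$ be the resulting map. By (a) we have $E(\Phi)\ge8\pi k$. Theorem \ref{thm:index} then gives $E(\Phi)/8\pi\ge k\ge E(\Phi)/7\pi-C\CA$, so that
\begin{equation}\label{eq:energybound}
8\pi k\le E(\Phi)\ll\CA(M,[g]).
\end{equation}
For all larger $k$, equality holds in (a) and the supremum is not attained. The statement about domains follows from \eqref{eq:SL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\kappa=2-\chi(M)$. The sequence $\Lambda_k(M,[g])-8\pi k$ is non-decreasing, starts at $0$ and eventually equals $\delta=\delta(M,[g])$. For the sphere, $\delta=0$. We prove by induction that
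\begin{equation}\label{eq:induction}
\delta\le C_1(2\kappa-1)\qquad\text{for }\kappa\ge1,
\end{equation}
where $C_1$ is a large universal constant. In view of \eqref{eq:SL}, this implies the theorem.

We first claim that $M$ contains a possibly empty family of disjoint conformal cylinders $(0,T_i)\times\Sph^1$, with $T_i\ge3$ and non-contractible core circles, such that
\begin{equation}\label{eq:thickthin}
\CA(M,[g])\ll\kappa+\sum_iT_i .
\end{equation}
For the projective plane $\CA$ is a constant. If $g_0$ is flat with systole $\ell$, then $\CA\ll\ell^{-2}$. Removing at most two closed geodesics leaves a flat cylinder of area $1$ and circumference $\ell$ or $2\ell$, which we use if $\ell$ is small. If $g_0$ is hyperbolic we use the collar theorem \cite{Bus}, treating one-sided geodesics in the orientation cover. The thick part contributes $O(\kappa)$ to $\CA$. The collar of a short geodesic of length $\ell_i$ contributes $O(1/\ell_i)$, and a component of the complement of the geodesic in its collar is a cylinder with $T_i\gg1/\ell_i$. This proves the claim.

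Assume that $\delta>0$, and let $k$ be the least index with $\Lambda_k(M,[g])=8\pi k+\delta$. By Proposition \ref{prop:known}(b) there is a harmonic map with $\ind(\Phi)\le k$ and $E(\Phi)=8\pi k+\delta$. It satisfies \eqref{eq:energybound}. If $\sum T_i\le\kappa$, then $\delta\le E(\Phi)\ll\kappa$ and \eqref{eq:induction} holds.

Otherwise $E(\Phi)\ll\sum T_i$, so some segment $(t,t+3)\times\Sph^1$ of one of the cylinders carries energy $O(1)$. Let $\psi$ equal $1$ outside this segment, vanish on its middle third, and be affine on the other two thirds. With $V=\abs{\nabla\Phi}^2$,
\[
\int_MV\psi^2-\abs{\nabla\psi}^2\ge E(\Phi)-C_2
\]
for a universal $C_2$. Cut $M$ along the middle circle of the segment, and close up the two new boundary circles with discs. This produces one or two closed connected surfaces $M_a$, with conformal structures extending that of the pieces. The Dirichlet indices $k_a$ of $V$ on the pieces satisfy $\sum k_a\le k$. Lemma \ref{lem:cut} therefore gives
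\[
8\pi k+\delta-C_2\le\sum_a\Lambda_{k_a}(M_a)\le8\pi k+\sum_a\delta(M_a).
\]
If there is one piece, then $\kappa_1=\kappa-2$. If there are two, then $\kappa_1+\kappa_2=\kappa$, and both terms are positive because the circle bounds no disc. In either case $\sum\delta(M_a)\le C_1(2\kappa-2)$ by induction. This gives \eqref{eq:induction} as soon as $C_1\ge C_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:twosided}]
Only the lower bound for $\gamma\ge1$ needs an argument. By Proposition \ref{prop:known}(a), $\Lambda_k(\gamma)-8\pi k\ge\Lambda_1(\gamma)-8\pi$. The right-hand side is positive for each $\gamma\ge1$ by \cite{Pet14}. It is at least $c\gamma$ for large $\gamma$, since every large genus contains a hyperbolic surface with $\lambda_1$ bounded below by a positive universal constant \cite{BM}.
\end{proof}

\section{The index of harmonic maps}\label{sec:index}

Until Section \ref{sec:closed}, $\Phi$ is a harmonic map from a neighbourhood of $\overline{D_1}$ to $\Sph^{n-1}$, and
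\[
V=\abs{\nabla\Phi}^2=4\abs{\Phi_z}^2 .
\]
Given $R\in[\frac12,1)$, we write $\Gamma=\del D_R$ and $\norm f_\Gamma^2=\int_\Gamma\abs f^2\de\theta$.

\subsection{A bundle with curvature of rank one}

Split the trivial bundle as $\C^n=\C\Phi\oplus\Phi^\perp$, and let $\nabla$ be the direct sum of the two induced connections. The matrix $J=\Phi_z\Phi^T-\Phi\Phi_z^T$ exchanges the summands, and
\[
\nabla_z=\del_z-J,\qquad\nabla_{\bar z}=\del_{\bar z}+J^*.
\]
We have $\nabla\Phi=0$ when $\Phi$ is viewed as a section of $\C\Phi$, and harmonicity means that $\nabla_{\bar z}\Phi_z=0$. Together with $[\del_z,\del_{\bar z}]=0$, this gives
\begin{equation}\label{eq:structure}
[\nabla_{\bar z},J]=0,\qquad[\nabla_z,J^*]=0,\qquad[\nabla_z,\nabla_{\bar z}]=[J,J^*].
\end{equation}

Let $\CL$ be the Hilbert space of square summable sequences $(s_0,s_1,\dots)$ in $\C^n$. Both $J$ and $\nabla$ act termwise on $\CL$-valued functions. Let $\sS(s_0,s_1,\dots)=(0,s_0,s_1,\dots)$ be the shift. Define the subbundle
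\[
\CE=\C\Phi\oplus\Phi^\perp\oplus\C\Phi\oplus\Phi^\perp\oplus\cdots
\]
of the trivial bundle with fibre $\CL$. It is preserved by $J\sS$ and by its adjoint, so it carries the unitary connection
\begin{equation}\label{eq:connection}
\BD_z=\nabla_z+J\sS,\qquad\BD_{\bar z}=\nabla_{\bar z}-J^*\sS^*.
\end{equation}
Let $\be=(\Phi,0,0,\dots)$, and let $P$ be the orthogonal projection of $\CE$ onto $\C\be$. On $\CE$ we have $\sS^*\sS=1$ and $\sS\sS^*=1-P$. Moreover $JJ^*\Phi=\abs{\Phi_z}^2\Phi$. Hence \eqref{eq:structure} yields
\begin{equation}\label{eq:curvature}
[\BD_z,\BD_{\bar z}]=JJ^*(1-\sS\sS^*)=\tfrac14VP .
\end{equation}

A section $s$ is called \emph{holomorphic} if $\BD_{\bar z}s=0$. The section $\be$ is holomorphic. Its derivative $\ba=\BD_z\be=(0,\Phi_z,0,\dots)$ satisfies $\abs\ba^2=V/4$ and, by \eqref{eq:curvature}, $\BD_{\bar z}\ba=-\frac14V\be$. To a holomorphic section $s$ we attach a function $u$ and two sections $\xi,\eta$ orthogonal to $\be$, by writing
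\begin{equation}\label{eq:components}
s=u\be+\xi,\qquad\BD_zs=u_z\be+\eta .
\end{equation}
Differentiating $u=\langle s,\be\rangle$ twice gives
\begin{equation}\label{eq:pde}
u_{\bar z}=\langle\xi,\ba\rangle,\qquad\Delta u+Vu=4\langle\eta,\ba\rangle .
\end{equation}

To describe the boundary terms, put $G(s_0,s_1,s_2,\dots)=(s_0,\sqrt2s_1,\sqrt2s_2,\dots)$. Let $\widetilde\BD$ be the unitary connection on $\CE$ obtained from \eqref{eq:connection} by replacing $\sS$ with the weighted shift $(s_0,s_1,s_2,\dots)\mapsto(0,\sqrt2s_0,s_1,s_2,\dots)$. Set
\[
B(s)=\int_\Gamma\langle-i\widetilde\BD_\theta Gs,Gs\rangle\de\theta .
\]

\begin{lemma}\label{lem:bochner}
Let $s$ be a holomorphic section which is smooth on $\overline{D_R}$. For every integer $j\ge0$,
\[
Q_{D_R}(z^ju)=R^{2j}\big(B(s)+j\norm{Gs}_\Gamma^2\big)-4\int_{D_R}\abs{z^j\eta+jz^{j-1}\xi}^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:curvature}, $\del_{\bar z}\langle\BD_zs,s\rangle=\abs{u_z}^2+\abs\eta^2-\frac14V\abs u^2$. We integrate, using $\int_{D_R}\del_{\bar z}F=\frac12\int_\Gamma zF\de\theta$ and $z\BD_zs=-i\BD_\theta s$. Since
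\[
\int_{D_R}\abs{\nabla u}^2=4\int_{D_R}\abs{u_z}^2-\int_\Gamma(-iu_\theta)\bar u\de\theta,
\]
the result is
\[
Q_{D_R}(u)+4\int_{D_R}\abs\eta^2=\int_\Gamma2\langle-i\BD_\theta s,s\rangle-(-iu_\theta)\bar u\de\theta .
\]
Write $\BD=\BD^0+\omega$, where $\BD^0$ preserves the splitting $\C\be\oplus\be^\perp$ and $\omega$ is off-diagonal. Then $\BD^0\be=0$ and $\widetilde\BD=\BD^0+\sqrt2\omega$. The last integrand equals
\[
(-iu_\theta)\bar u+2\langle-i\BD^0_\theta\xi,\xi\rangle+2\langle-i\omega_\theta s,s\rangle .
\]
As $Gs=u\be+\sqrt2\xi$, this is the integrand of $B(s)$, which proves the case $j=0$. The general case follows by applying it to the holomorphic section $z^js$.
\end{proof}

\subsection{Negative directions --- the Neumann setting}

The next proposition plays the role of the Riemann--Roch theorem. The rank of $\CE$ is infinite, but its curvature is of trace class, so there is still a finite index.

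\begin{prop}\label{prop:RR}
Let $N_0$ be the Neumann index of $V$ on $D_R$, and let $\alpha=(2N_0+3)^{-1}$. There is a complex vector space $\CH$ of holomorphic sections, smooth on $\overline{D_R}$, such that
\[
\dim\CH\ge\frac{E(D_R)}{4\pi}-1
\]
and every $s\in\CH$ has the following properties.
\begin{enumerate}
\item[(i)] $B(s)\le-\alpha\norm{Gs}_\Gamma^2$, and $s=0$ if $\norm{Gs}_\Gamma=0$.
\item[(ii)] The map $Gs$ extends to $\hat s\in H^1(D_1;\CL)$, with $\norm{\hat s}_{L^2(D_1\setminus D_R)}\ll\norm{Gs}_\Gamma$ and
\[
\del_{\bar z}\hat s=A\hat s,\qquad
A=\begin{cases}GJ^*(\sS^*-1)G^{-1}&\text{in }D_R,\\ \theta_{\bar z}\,A_\Gamma(\theta)&\text{in }D_1\setminus D_R.\end{cases}
\]
Here $A_\Gamma$ is the operator on $\CL$, linear in $J$ and $J^*$, for which $\widetilde\BD_\theta=\del_\theta-A_\Gamma$ along $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
Trivialise $\CE$ by $\BD$-parallel transport along rays from the origin. In this frame the connection form of $\BD$ is the radial integral of the curvature. It is therefore a smooth function with values in the trace class. The difference $\widetilde\BD-\BD=(\sqrt2-1)\omega$ has rank at most two and trace zero. Since $[\BD_x,\BD_y]=-\frac i2VP$ by \eqref{eq:curvature}, on $\Gamma$ we have
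\[
-i\widetilde\BD_\theta=-i\del_\theta+K(\theta),\qquad\int_0^{2\pi}\tr K\de\theta=-\tfrac12E(D_R),
\]
with $K$ self-adjoint and of trace class.

Let $U(\theta)$ solve $U'=-iKU$ with $U(0)=1$. Then $U(2\pi)$ is unitary and $U(2\pi)-1$ is of trace class. Write its eigenvalues as $e^{-2\pi i\vartheta_l}$, where $\vartheta_l\in(-\frac12,\frac12]$ and $\sum\abs{\vartheta_l}<\infty$. For the moment let $\alpha\in(0,\frac12)$ be arbitrary. Let $\Theta$ be the self-adjoint operator with spectrum in $(-\alpha,1-\alpha]$ such that $U(2\pi)=e^{-2\pi i\Theta}$. It is of trace class, and
\begin{equation}\label{eq:trace}
\tr\Theta=\sum_l\vartheta_l+\#\{l:\vartheta_l\le-\alpha\}.
\end{equation}
The function $h(\theta)=U(\theta)e^{i\theta\Theta}$ is a smooth loop of unitary operators, with $h-1$ of trace class, and
\begin{equation}\label{eq:conjugation}
h^{-1}(-i\del_\theta+K)h=-i\del_\theta+\Theta .
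\end{equation}
The Fredholm determinant of $h$ has winding number
\[
d=\frac{E(D_R)}{4\pi}+\tr\Theta .
\]

Let $\Pi$ be the projection onto non-negative Fourier modes on $\Gamma$. Define $\CH$ as the kernel of
\begin{equation}\label{eq:fredholm}
H^1(D_R)\longrightarrow L^2(D_R)\oplus\Pi H^{1/2}(\Gamma),\qquad s\longmapsto\big(\BD_{\bar z}s,\ \Pi(h^{-1}Gs)\big),
\end{equation}
where all functions take values in the fibre of $\CE$ at the origin. We claim that this operator is Fredholm of index $d$.

Multiplication by a continuous function with values in the compact operators is a compact map from $H^1$ to $L^2$. So we may replace $\BD_{\bar z}$ by $\del_{\bar z}$. The latter is onto, and its kernel is identified with $\Pi H^{1/2}(\Gamma)$ by taking boundary values. We are left with the Toeplitz operator whose symbol, up to a constant factor, is $g=h^{-1}G/\sqrt2$. This is a smooth loop of invertible operators with $g-1$ of trace class. The Toeplitz operator with symbol $g^{-1}$ is then an inverse modulo compact operators. Compressing $g-1$ to a large finite-dimensional subspace gives a homotopic loop of matrices. By the matrix index theorem \cite{GK}, the index is minus the winding number of $\det g$. Since $\det(G/\sqrt2)=1/\sqrt2$, the index is $d$. In particular $\dim\CH\ge d$.

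Let $s\in\CH$. Then $f=h^{-1}Gs|_\Gamma$ has only negative Fourier modes, so it extends holomorphically to $\abs z>R$, with $L^2$ means on circles at most $\norm{Gs}_\Gamma$. For $\abs z>R$ put
\[
\hat s(z)=h(\theta)\,(\abs z/R)^{\Theta}f(z)=U(\theta)\,(z/R)^\Theta f(z),
\]
regarded as a vector in the fibre $\CE_{Re^{i\theta}}\subset\CL$. The first expression shows that $\hat s$ is single-valued and agrees with $Gs$ on $\Gamma$. In the second, $(z/R)^\Theta f$ is locally holomorphic and $U$ is parallel transport for $\widetilde\BD$. This gives the equation in (ii) outside $D_R$. Inside, that equation is a restatement of $\BD_{\bar z}s=0$, so (ii) is proved.

The coefficient $A$ is smooth in $\theta$. Interior estimates for $\del_{\bar z}$, applied to difference quotients in $\theta$, show that every $\del_\theta^j\hat s$ is in $H^1$ near $\Gamma$. The equation then controls the radial derivatives from the inside, so $s$ is smooth on $\overline{D_R}$.

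On negative modes $-i\del_\theta+\Theta\le-\alpha$, so \eqref{eq:conjugation} gives the inequality in (i). By \eqref{eq:curvature}, a non-zero holomorphic section satisfies $\Delta\log\abs s^2\ge-V$, and by the maximum principle it cannot vanish identically on $\Gamma$. This proves (i).

It remains to bound $d$ from below. By (i) and Lemma \ref{lem:bochner}, $Q_{D_R}(u)<0$ for every non-zero $s\in\CH$. Hence $d\le N_0$, for every $\alpha\in(0,\frac12)$. Letting $\alpha\to0$ in \eqref{eq:trace}, we see that the number $p$ of negative $\vartheta_l$ is finite and that
\[
\frac p2\le\sum_l\vartheta_l+p\le N_0 .
\]
For $\alpha=(2N_0+3)^{-1}$ it follows that $\tr\Theta\ge-\alpha p\ge-1$, as required.
\end{proof}

\begin{remark}
Letting $\alpha\to0$ in this proof also shows that $N_0\ge E(D_R)/4\pi$. Equality holds for the identity map of a hemisphere. For the map $(\cos tx,\sin tx)$ composed with a Riemann map, this is the inequality conjectured by P\'olya for Neumann eigenvalues, in the case of simply connected planar domains with analytic boundary. No priority is claimed for that special case.
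\end{remark}

We will need to know that $\alpha$ is not too small. The following upper bound is obtained by the heat kernel method of Cheng and Tysk \cite{CT}.

\begin{lemma}\label{lem:upper}
If $R\le1-\eps$ and $E=E(D_1)\ge1$, then $N_0\le C_\eps E$.
\end{lemma}

\begin{proof}
The function $q=\Phi_z\cdot\Phi_z$ is holomorphic, so $\abs q\le C_\eps E$ on $D'=D_{1-\eps/2}$. Let $F$ be a primitive of $q$, and put
\[
X=\big(\Phi,\ E^{1/2}z-E^{-1/2}\bar F\big):D'\to\R^n\times\C .
\]
Then $X_z\cdot X_z=0$, so $X$ is a conformal immersion. Its area density $\rho$ satisfies $\rho\ge1+V/2$ and $\int_{D'}\rho\le C_\eps E$. Its mean curvature vector has length $V/\rho\le2$.

The Michael--Simon inequality \cite{MS}, whose constant does not depend on the codimension, gives $\norm v_2\ll\norm{\nabla v}_1+\norm v_1$ in the induced metric, for compactly supported $v$. Applying this to $v^2$ and interpolating, we get the Nash inequality $\norm v_2^2\ll\norm v_1(\norm{\nabla v}_2+\norm v_2)$. Hence the Dirichlet heat kernel at time $1$ is $O(1)$, see \cite{Dav}. Taking its trace, the number of Dirichlet eigenvalues of the induced metric in $[0,\lambda]$ is at most $C_\eps e^\lambda E$.

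Fix a bounded extension operator $u\mapsto u'$ from $H^1(D_R)$ to $H^1_0(D')$. If $Q_{D_R}(u)\le0$, then
\[
\int_{D'}\abs{\nabla u'}^2\le C_\eps\int_{D_R}(V+1)\abs u^2\le2C_\eps\int_{D'}\rho\abs{u'}^2 .
\]
The lemma follows from the min-max principle.
\end{proof}

\subsection{Negative directions --- the Dirichlet setting}

Neumann indices of disjoint discs cannot be added to bound the index of a surface from below, but Dirichlet indices can. We therefore need the following local estimate.

\begin{prop}\label{prop:local}
Let $0<\eps<\frac14$ and $E=E(D_1)$. The Dirichlet index $N$ of $V$ on $D_1$ satisfies
\[
N\ge\frac3{20\pi}E(D_{1-2\eps})-C_\eps\big(1+E^{3/4}\big).
\]
\end{prop}

In this subsection implied constants may depend on $\eps$. We may and do assume that $E$ is large in terms of $\eps$.

\subsubsection{Sections with small boundary values}

The map $\Phi$ may concentrate at arbitrarily small scales, so the circle $\Gamma$ has to be chosen with care. We write $\norm\xi$ and $\norm\eta$ for norms in $L^2(D_R)$. For $s\in\CH$ we put
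\[
\beta(s)=\sup_\Gamma\big(\abs u+\abs{u_\theta}\big).
\]

\begin{lemma}\label{lem:circle}
There are a radius $R\in[1-2\eps,1-\eps]$, with $\abs\ba\ll E$ on $\Gamma$, and a subspace $\CH'\subset\CH$ of codimension $O(E^{3/4})$ on which
\begin{equation}\label{eq:small}
\beta(s)\le E^{-10}\big(\norm{Gs}_\Gamma+\norm\xi\big).
\end{equation}
\end{lemma}

\begin{proof}
By small energy regularity \cite{Sch}, there is $\eps_0>0$ such that $E(D(x,2t))\le\eps_0$ implies $\abs{\nabla^j\Phi}\le C_jt^{-j}$ on $D(x,t)$. The constants do not depend on $n$, since they come from the Bochner inequality $\Delta V\ge-2V^2$ and from estimates for the Laplacian on Hilbert space valued functions. For $\abs x\le1-\eps$ let
\[
r(x)=\max\{t\le\eps/4:E(D(x,2t))\le\eps_0\}.
\]
This is a positive $1$-Lipschitz function.

Let $t<\eps/4$. If $r(x)\le t$, then $E(D(x,2t))\ge\eps_0$. Taking a maximal $4t$-separated subset, we cover $\{r\le t\}$ by at most $E/\eps_0$ discs of radius $4t$. This set therefore has area $O(\min(1,Et^2))$, which gives $\int r^{-1}\ll E^{1/2}$. It also meets $\del D_R$ only for a set of radii $R$ of measure $O(Et)$. So we can choose $R\in[1-2\eps,1-\eps]$ such that
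\begin{equation}\label{eq:goodcircle}
\int_\Gamma\frac{\de\theta}r\ll E^{1/2},\qquad\min_\Gamma r\gg E^{-1}.
\end{equation}
In particular $\abs\ba\ll E$ on $\Gamma$.

Let $s\in\CH$ and $\nu=\norm{Gs}_\Gamma+\norm\xi$. By \eqref{eq:pde}, $\norm{u_{\bar z}}_{L^1(D_R)}\le E^{1/2}\norm\xi$. The Cauchy--Pompeiu formula then gives $\norm u_{L^1(D_R)}\ll E^{1/2}\nu$. Hence the extension in Proposition \ref{prop:RR}(ii) satisfies
\[
\norm{\hat s}_{L^1(D_1)}\ll E^{1/2}\nu .
\]

Fix $x\in\Gamma$ and write $r=r(x)$. On $D(x,r/2)$ the coefficient in the equation $\del_{\bar z}\hat s=A\hat s$ satisfies $\norm{\del_\theta^jA}\le C_jr^{-1-j}$ in operator norm. Rescale this disc to unit size. Interior estimates for $\del_{\bar z}$ bound the $H^1$ norm of $\hat s$ on a smaller disc by its $L^1$ norm. Differentiating the equation in $\theta$ and iterating, they bound the $H^1$ norm of each $(r\del_\theta)^j\hat s$ in the same way. Taking traces on $\Gamma$ and using \eqref{eq:goodcircle}, we obtain
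\begin{equation}\label{eq:derivatives}
\abs{\del_\theta^ju}\le C_jr^{-j-2}\norm{\hat s}_{L^1(D_1)}\le C_j'r^{-j}E^3\nu\qquad\text{on }\Gamma\cap D(x,r/4).
\end{equation}

By \eqref{eq:goodcircle}, we can divide $\Gamma$ into $O(E^{3/4})$ arcs, on each of which $\int r^{-1}\de\theta\le E^{-1/4}$. Since $r$ is Lipschitz, an arc with initial point $x$ has length $O(E^{-1/4}r(x))$. Let $\CH'$ consist of the sections for which $u,\del_\theta u,\dots,\del_\theta^{60}u$ vanish at all the initial points. For such a section, Taylor's formula and \eqref{eq:derivatives} with $j=61$ give, on each arc,
\[
\abs u+\abs{u_\theta}\ll(E^{-1/4}r)^{60}\,r^{-61}E^3\nu\ll E^{-11}\nu .
\]
This implies \eqref{eq:small} for large $E$.
\end{proof}

\subsubsection{Multiplication by the coordinate}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take $R$ and $\CH'$ from Lemma \ref{lem:circle}, and put $E'=E(D_{1-2\eps})$. By Proposition \ref{prop:RR} and Lemma \ref{lem:upper},
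\begin{equation}\label{eq:dimH}
\dim\CH'\ge\frac{E'}{4\pi}-O(E^{3/4}),\qquad\alpha\gg E^{-1}.
\end{equation}

\emph{Step 1: the negative space.} Let $Q=Q_{D_1}$, viewed as a Hermitian form on $H^1_0(D_1;\C)$ with the Dirichlet inner product. Let $T$ be the compact self-adjoint operator whose quadratic form is $\norm w_V^2=\int V\abs w^2$. Then $Q$ is represented by $1-T$, and the spectral decomposition gives $Q=Q_+-Q_-$ with $Q_\pm\ge0$. Both $Q_\pm$ are invariant under complex conjugation.

The spectral subspace $W$ on which $T>1$ has dimension $N$. Split it orthogonally as $W=W_1\oplus W_2$, where $W_1$ is the spectral subspace on which $(1-E^{-1/2})T>1$. Thus
\begin{equation}\label{eq:robust}
\norm{\nabla w}_{L^2}^2\le\norm w_V^2\le E^{1/2}\abs{Q(w)}\qquad\text{for }w\in W_1 .
\end{equation}
The dimension $N_1$ of $W_1$ is the Dirichlet index of $(1-E^{-1/2})V$. Apply Lemma \ref{lem:cut} and Proposition \ref{prop:known}(d) to $D_1\subset\Sph^2$, with a fixed cut-off function equal to $1$ on $D_{1-2\eps}$. This gives
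\begin{equation}\label{eq:N1}
N_1\ge\frac{E'}{8\pi}-O(E^{1/2}).
\end{equation}

\emph{Step 2: a space of almost null functions.} For $s\in\CH'$ and $j=0,1,2$, let $u_j\in H^1_0(D_1)$ be the function which equals $z^ju$ on $D_R$ and is affine along each ray in $D_1\setminus D_R$. With $\beta=\beta(s)$,
\begin{equation}\label{eq:outside}
\int_{D_1\setminus D_R}\abs{\nabla u_j}^2+V\abs{u_j}^2\ll E\beta^2 .
\end{equation}
Consider the complex vector space
\[
Z=\{s\in\CH':u_0\perp W,\ u_2\perp W_2\},\qquad\dim Z\ge\dim\CH'-N-(N-N_1).
\]
For $s\in Z$, Lemma \ref{lem:bochner}, Proposition \ref{prop:RR}(i) and \eqref{eq:outside} give
\[
0\le Q(u_0)\le-\alpha\norm{Gs}_\Gamma^2-4\norm\eta^2+O(E\beta^2).
\]
So each of $\norm{Gs}_\Gamma$, $\norm\eta$ and $Q(u_0)^{1/2}$ is $O(E\beta)$. Inserting this in \eqref{eq:small}, we get $\beta\le2E^{-10}\norm\xi$. In particular $\xi=0$ forces $s=0$.

From now on let $s\in Z$ be non-zero, normalised so that $\norm\xi=1$. Then
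\begin{equation}\label{eq:tiny}
\beta+\norm{Gs}_\Gamma+\norm\eta+Q(u_0)^{1/2}\le E^{-8}.
\end{equation}
Since $B(s)\le0$, Lemma \ref{lem:bochner} with $j=1$ and $j=2$ now shows that
\begin{equation}\label{eq:u1u2}
Q(u_1)\le-3,\qquad Q(u_2)\le1 .
\end{equation}

\emph{Step 3: the bound $Q_+(u_2)\ll E^{1/2}$.} Let $w$ be the orthogonal projection of $u_2$ onto $W$. Then $w\in W_1$ by the definition of $Z$, and
\[
Q_-(u_2)=\abs{Q(w)}=\abs{Q(u_2,w)} .
\]
For functions in $H^1_0(D_1)$ we can write $Q(u_2,w)=\int_{D_1}4\,\del_{\bar z}u_2\,\del_z\bar w-Vu_2\bar w$. Integrate by parts in $D_R$, and apply \eqref{eq:pde} to the section $z^2s$. Using \eqref{eq:outside} and \eqref{eq:robust} for the integral over $D_1\setminus D_R$, we obtain
\[
Q(u_2,w)=-4\int_{D_R}\langle z^2\eta+2z\xi,\ba\rangle\bar w+2\int_\Gamma\bar zz^2\langle\xi,\ba\rangle\bar w\de\theta+O\big(E^{1/2}\beta\norm w_V\big).
\]
The first term is $O(\norm w_V)$, because $\abs\ba^2=V/4$. The second is $O(E\norm{Gs}_\Gamma\norm{\nabla w}_{L^2})$, by Lemma \ref{lem:circle} and the trace inequality. By \eqref{eq:tiny} and \eqref{eq:robust},
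\[
\abs{Q(w)}\ll\norm w_V\le E^{1/4}\abs{Q(w)}^{1/2}.
\]
Hence $Q_-(u_2)\ll E^{1/2}$. By \eqref{eq:u1u2}, the same bound holds for $Q_+(u_2)$.

\emph{Step 4: real and imaginary parts.} Since $\nabla z\cdot\nabla z=0$, on $D_R$ we have
\[
\nabla(zu)\cdot\nabla(zu)-V(zu)^2=\nabla u\cdot\nabla(z^2u)-Vu\,(z^2u).
\]
With \eqref{eq:outside}, this gives $Q(u_1,\bar u_1)=Q(u_0,\bar u_2)+O(E\beta^2)$. As $u_0\perp W$, the Cauchy--Schwarz inequality for $Q_+$ yields
\[
\abs{Q(u_0,\bar u_2)}=\abs{Q_+(u_0,\bar u_2)}\le Q(u_0)^{1/2}Q_+(u_2)^{1/2}\ll E^{-7}.
\]
It follows from \eqref{eq:u1u2} that
\[
Q(\re u_1)=\tfrac12Q(u_1)+\tfrac12\re Q(u_1,\bar u_1)<0 .
\]
This holds for every non-zero $s\in Z$. So the real-linear map $s\mapsto\re u_1$ is injective on $Z$, and $Q$ is negative definite on its image. The image is a space of real functions of real dimension $2\dim Z$. Therefore
\[
N\ge2\dim Z\ge2\dim\CH'-4N+2N_1 .
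\]
By \eqref{eq:dimH} and \eqref{eq:N1}, $5N\ge\frac{3}{4\pi}E'-O(E^{3/4})$. This is the required estimate.
\end{proof}

\subsection{From discs to closed surfaces}\label{sec:closed}

\begin{proof}[Proof of Theorem \ref{thm:index}]
We work with the metric $g_0$, for which $\varrho$ is $1$-Lipschitz. By Vitali's lemma, $M$ is covered by $O(\CA)$ balls $B_i=B(x_i,\varrho(x_i)/100)$ such that the balls $4B_i$ have bounded overlap. Identify each $4B_i$ conformally with $D_1$, sending $x_i$ to $0$. Then $B_i$ lies in $D_{1/2}$, and the transition maps are uniformly bi-Lipschitz.

For small $t>0$, choose $R_i\in[\frac12,\frac34]$ so that the annulus $\big\lvert\abs z-R_i\big\rvert<t$ in the $i$-th chart carries energy $O(tE(4B_i))$. Let $S$ be the union of these annuli. We fix a universal $t$ for which $E(S)\le0.01E(\Phi)$. Let $O_i$ be the disc $\abs z<R_i$ in the $i$-th chart, and put
\[
U_i=O_i\setminus\bigcup_{j<i}\overline{O_j}.
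\]
These open sets are disjoint and cover $M\setminus S$. In the $i$-th chart, the distance from $U_i\setminus S$ to the complement of $U_i$ is at least a universal $t'>0$.

Choose finitely many disjoint closed discs in the open unit square with total area greater than $0.995$. Repeat them periodically and rescale, to obtain a packing of $\C$ by discs of diameter less than $t'$. Let $\eps=10^{-3}$. For a disc $D$ of the packing, let $D^-$ be the concentric disc smaller by the factor $1-2\eps$. The discs $D^-$ have density greater than $0.99$.

By averaging over translations, for each $i$ there is a translate of the packing whose discs $D^-$ carry at least $0.99E(U_i\setminus S)$ of the energy in $U_i\setminus S$. Keep only those discs of the translate which meet $U_i\setminus S$. They are contained in $U_i$, and there are $O(1)$ of them.

Altogether we obtain $O(\CA)$ disjoint conformal discs $D\subset M$ with $\sum E(D^-)\ge0.98E(\Phi)$. The sum of their Dirichlet indices is at most $\ind(\Phi)$. Apply Proposition \ref{prop:local} to each of them, and use $C_\eps(1+x^{3/4})\le0.004x/\pi+O(1)$. We find
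\[
\ind(\Phi)\ge\frac{0.15\cdot0.98-0.004}{\pi}E(\Phi)-O(\CA)\ge\frac{E(\Phi)}{7\pi}-O(\CA).\qedhere
\]
\end{proof}

\end{document}
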